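\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\bif}{\mu_{\mathrm{bif}}}

\begin{document}

\title[Equidistribution of rational surface automorphisms]{Counting and equidistribution of rational surface automorphisms}
\author{Claude}
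\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the plane Cremona transformations of a given degree $d\geq 2$ that lift to rigid automorphisms of rational surfaces. We prove that their number grows exponentially at rate $d$ with the number of blown up points, and that they equidistribute towards a bifurcation measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Cremona transformation of the plane becomes an automorphism after finitely many blowups when the orbits of the base points of its inverse end on its own base points. Such maps are a two-dimensional counterpart of postcritically finite rational functions. In both cases some marked orbits are required to be finite, and this imposes as many equations as there are moduli. For rational functions, the solutions are known to equidistribute towards a bifurcation measure (\emph{see} \cite{Le}, \cite{FG}, \cite{GOV}, \cite{YZ}, \cite{Ga}).

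For Cremona transformations, even the existence of solutions is delicate. The general realization theorems of McMullen \cite{Mc}, Diller \cite{Di} and Uehara \cite{Ue} all rely on an invariant cubic (\emph{see} \cite{Ki} for a recent account). In the cuspidal case they produce one map for each suitable eigenvalue on the Picard group, hence at most $N+1$ maps if $N$ points are blown up. Examples of Bedford and Kim \cite{BK} show that other solutions exist. Cantat, D\'eserti and Xie \cite[Part A]{CDX} raised the problem of locating the accumulation loci of these maps, and asked in particular whether they are Zariski dense among transformations of degree $d$. In this paper we determine their growth rate and their limit distribution, in every degree.

\medskip
Here is the setting; precise definitions are given in \S\ref{prelim}. A \emph{type} of degree $d\geq 2$ records the combinatorics of a map $f$ with $k$ base points $p_1,\dots,p_k$ whose inverse has base points $q_1,\dots,q_k$. Every irreducible component of the variety of Cremona transformations of degree $d$ comes from a type. General maps of a given type, with labelled base points and up to linear conjugacy, are parametrized by a smooth variety $\cM$ of dimension $2k$. For quadratic maps, $k=3$.

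Given a permutation $\tau\in\mathfrak{S}_k$ and positive integers $\bn=(n_1,\dots,n_k)$ of sum $|\bn|$, consider in $\cM$ the equations
\[
f^{n_i}(q_i)=p_{\tau(i)},\qquad 1\leq i\leq k.
\]
Each solution lifts to an automorphism of the plane blown up at $|\bn|+k$ points, whose entropy is close to $\log d$ if all $n_i$ are large. We denote by $\Rig(\tau,\bn)$ the set of isolated solutions, and we count its points without multiplicity. Our first result (Theorem \ref{lower} and Proposition \ref{upper}) is:

\begin{theoalph}\label{A}
Fix a type of degree $d\geq 2$. There is a constant $C$ with the following property. For every $b\in(1,d)$, if all $n_i$ are large enough, then for every $\tau$
\[
b^{|\bn|}\leq \#\,\Rig(\tau,\bn)\leq C\,d^{|\bn|}.
\]
\end{theoalph}

To describe where these maps lie, we use the orbits of the base points. Each of $f^m(q_i)$ and $f^{-m}(p_i)$ is a rational map from $\cM$ to $\PP^2$. If $\omega$ is the Fubini--Study form of mass one, we put
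\[
\mu_m=d^{-2km}\bigwedge_{i=1}^k \big(f^m(q_i)\big)^*\omega\wedge\big(f^{-m}(p_i)\big)^*\omega .
\]
This is a finite positive measure on $\cM(\mathbb{C})$. The next two statements are proved together as Theorem \ref{equi}.

\begin{theoalph}\label{B}
The measures $\mu_m$ converge weakly to a finite nonzero measure $\bif$, which gives no mass to proper algebraic subsets of $\cM$.
\end{theoalph}

\begin{theoalph}\label{C}
Fix $\varepsilon>0$. If $|\bn|\to\infty$ with $\min_i n_i\geq\varepsilon|\bn|$, and $\tau$ varies arbitrarily, then
\[
\frac{1}{\#\,\Rig(\tau,\bn)}\sum_{f\in\Rig(\tau,\bn)}\delta_f\;\longrightarrow\;\frac{\bif}{\bif(\cM)}\cdot
\]
\end{theoalph}

In particular these automorphisms accumulate at every point of the support of $\bif$, and the question of \cite{CDX} has a positive answer over $\mathbb{C}$. Our upper bound is in fact $(\bif(\cM)+o(1))\,d^{|\bn|}$. We expect it to be an asymptotic equality in the range of Theorem \ref{C}, but we do not prove this.

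\medskip
The lower bound starts from one automorphism of McMullen's kind (\S\ref{cusp}). As in Grivaux \cite{Gr}, we compute its action on $\mathrm{H}^1(X,\mathrm{T}X)$. There is no nonzero fixed vector, so its orbit relations can be broken independently of each other. We break them by $p$-adically small amounts (\S\ref{padic}). An orbit that comes back close to a base point can then be sent in any direction, and this produces exponentially many new automorphisms. Lifting isolated solutions from finite fields is a method that we take from Xie \cite{Xi}. The proof of the key finiteness statement, Proposition \ref{finite}, borrows from Dujardin and Favre \cite{DF} the idea of confronting forward and backward dynamics along a curve through Galois equidistribution.

Equidistribution of small points on parameter spaces is available thanks to K\"uhne \cite{Ku}, Yuan--Zhang \cite{YZ} and Gauthier \cite{Ga}, and has been applied to families of H\'enon maps \cite{Zh}. The new difficulty here is that the marked orbits come close to indeterminacy points. For a single map, Jonsson and Reschke \cite{JR} control this phenomenon by heights. In \S\ref{heights} we show that in families it costs only $O(d^{j/2})$ at time $j$. The proofs are completed in \S\ref{conclusion}.

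\section{Preliminary results}\label{prelim}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Moduli of Cremona transformations} $ $

\medskip
-- For $k\geq3$, let $\mathbb{Z}^{1,k}$ be the lattice with orthogonal basis $e_0,\dots,e_k$, where $e_0^2=1$ and $e_i^2=-1$ for $i\geq1$. The Weyl group $W_k$ is generated by the permutations of $e_1,\dots,e_k$ and the reflection in $e_0-e_1-e_2-e_3$. A \emph{type of degree} $d\geq2$ is an element $w$ of $W_k$ such that
\[
w(e_0)=de_0-\sum_i m_ie_i,\qquad w(e_j)=m'_je_0-\sum_i a_{ij}e_i\quad(1\leq j\leq k),
\]
with all $m_i,m_j'\geq1$. Since $\sum m_i^2=\sum m_j'^2=d^2-1$, we have $m_i,m'_j\leq d-1$.

\medskip
-- A \emph{marked map of type $w$} is a Cremona transformation $f$, together with $k$ distinct points $p_i$ and $k$ distinct points $q_j$ of $\PP^2$, such that $f$ lifts to an isomorphism $\mathrm{Bl}_{p}\,\PP^2\to\mathrm{Bl}_q\,\PP^2$ whose pullback on Picard lattices is $w$. The general member of any irreducible component of the variety of transformations of degree $d$ is of this form \cite{BCM}, \cite{BC}.

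\medskip
-- The indeterminacy set $\Ind(f)=\{p_1,\dots,p_k\}$ is contained in the union $\Exc(f)$ of the contracted curves, and each of these curves is mapped to some $q_j$. The map $f$ is an isomorphism from $\PP^2\setminus\Exc(f)$ to $\PP^2\setminus\Exc(f^{-1})$.

\medskip
-- We fix $w$ from now on. Let $\cM$ be the variety of marked maps of type $w$ such that $(p_1,p_2,p_3,q_1)$ is the standard projective frame. The configurations $(p_i)$ for which the classes $w(e_j)$ are represented by disjoint $(-1)$-curves form a Zariski open set. Contracting these curves gives a plane, and $f$ is determined by an identification of this plane with $\PP^2$. Hence $\cM$ is a smooth, geometrically irreducible, quasi-projective variety over $\mathbb{Q}$ of dimension $2(k-3)+6=2k$. It is nonempty by Proposition \ref{seed} below.

\subsection{Orbit data}

For a parameter $t\in\cM$ with underlying map $f$, we put
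\[
x_{i,j}=f^j(q_i),\qquad y_{i,j}=f^{-j}(p_i).
\]
We say that $x_{i,n}$ is \emph{regular} if $x_{i,j}\notin\Exc(f)$ for $0\le j<n$, and that $y_{i,n}$ is regular if $y_{i,j}\notin\Exc(f^{-1})$ for $0\le j<n$.

Let $V(\tau,\bn)$ be the locally closed subset of $\cM$ where, for every $i$, we have $x_{i,j}\notin\Ind(f)$ for $j<n_i$ and $x_{i,n_i}=p_{\tau(i)}$. Its isolated points form a finite Galois-stable set $\Rig(\tau,\bn)\subset\cM(\overline{\mathbb{Q}})$. We write $n_{\min}$ and $n_{\max}$ for the smallest and largest $n_i$.

\begin{lem}\label{orbit}
On $V(\tau,\bn)$, the points $x_{i,j}$ with $0\leq j\leq n_i$ are regular and pairwise distinct, and $x_{i,j}=y_{\tau(i),n_i-j}$. The map $f$ lifts to an automorphism of the blowup of these points.
\end{lem}

\begin{proof}
The point $x_{i,j}$ determines $i$ and $j$, because its orbit first meets $\Ind(f)$ at $p_{\tau(i)}$ after $n_i-j$ steps. If $x_{i,j}\in\Exc(f)$ with $j<n_i$, then $x_{i,j+1}=x_{l,0}$ for some $l$, which is therefore impossible. The other assertions follow.
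\end{proof}

\subsection{Free classes and small points} $ $

\medskip
-- We denote by $h$ the logarithmic Weil height on projective spaces, computed with Euclidean norms at archimedean places. It is nonnegative, and additive under Segre embeddings.

\medskip
-- Let $Y\subset\PP^r$ be an irreducible projective variety of dimension $D$, with hyperplane class $H$. For a rational map $\psi\colon Y\dashrightarrow\PP^s$, we denote by $[\psi]$ the pullback of the hyperplane class to any birational model on which $\psi$ is a morphism. We call such classes \emph{free}. A product of $D$ free classes is a well-defined nonnegative integer, and $(\psi^*\omega)^D$ defines a measure of mass $[\psi]^D$ on $Y(\mathbb{C})$.

\medskip
-- The diagonal of $\PP^2\times\PP^2$ is the zero locus of a section of a globally generated bundle of rank two. By \cite[Chap.~12]{Fu}, if $D=2s$ and $\psi_i,\psi'_i\colon Y\to\PP^2$ are morphisms for $1\le i\le s$, the number of isolated solutions of the equations $\psi_i=\psi_i'$ is at most
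\begin{equation}\label{bezout}
\prod_{i=1}^s\big([\psi_i]^2+[\psi_i][\psi_i']+[\psi_i']^2\big).
\end{equation}

\medskip
We will use the following form of the equidistribution theorem twice. It is a variant of Gauthier's theorem on quasi-small points \cite{Ga}, and is proved in Appendix \ref{app}.

\begin{pro}\label{small}
Let $Y\subset\PP^r$ be geometrically irreducible of dimension $D$ over a number field $K\subset\mathbb{C}$. Let $\psi_m\colon Y\dashrightarrow\PP^{s_m}$ be rational maps over $K$, and let $d_m$ be positive integers. Put $L_m=[\psi_m]/d_m$ and $h_m=h\circ\psi_m/d_m$. Let $S_n\subset Y(\overline{K})$ be nonempty finite sets, stable under $\mathrm{Gal}(\overline K/K)$. Assume that:
\begin{enumerate}
\item[(i)] $L_m^D\geq c$ and $(L_m+H)^D\leq C$ for all large $m$;
\item[(ii)] the proportion of points of $S_n$ lying in any given proper closed subset of $Y$ tends to zero;
\item[(iii)] $h$ is bounded on $\bigcup_n S_n$, each $\psi_m$ is defined on $S_n$ for $n$ large, and $\limsup_n\max_{S_n}h_m\to0$ as $m\to\infty$.
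\end{enumerate}
Then the uniform probability measures on $S_n$ and the measures $(\psi_m^*\omega)^D/[\psi_m]^D$ converge weakly on $Y(\mathbb{C})$ to the same limit.
\end{pro}

\section{An automorphism fixing a cuspidal cubic}\label{cusp}

\subsection{Construction}

We use the method of \cite{Mc}, \cite{Di} and \cite{Ue}. Let $\sC$ be a cuspidal cubic. Choose a coordinate $\xi$ identifying $\sC^{\mathrm{reg}}$ with $\mathbb{C}$, such that three points are collinear exactly when their coordinates add up to $1$. A line bundle $L$ on $\sC$ is determined by its degree and by the sum $\rho(L)$ of the coordinates of a divisor representing it.

\begin{pro}\label{seed}
For every large integer $M$, put $\nu_i=iM$. There is a point $t_0\in V(\mathrm{id},\nu)$, defined over $\overline{\mathbb{Q}}$, whose map preserves a cuspidal cubic and acts on it by $\xi\mapsto\delta\xi$. The number $\delta$ is real and tends to $1/d$ as $M\to\infty$. The points $q_i$ lie on the smooth locus of the cubic, and their coordinates $\zeta_i$ belong to pairwise distinct classes of $\mathbb{C}^\times/\delta^{\mathbb{Z}}$.
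\end{pro}

\begin{proof}
Put $\xi_i=\delta^{\nu_i}\zeta_i$, and consider the following equations in $(\delta,\zeta_1,\dots,\zeta_k)$:
\begin{equation}\label{eigen}
\delta\Big(d-\sum_i m_i\xi_i\Big)=1,\qquad \zeta_j=\delta\Big(m_j'-\sum_i a_{ij}\xi_i\Big).
\end{equation}
As $M\to\infty$, they converge locally uniformly on $|\delta|<1$ to a system with the simple solution $\delta=1/d$, $\zeta_j=m'_j/d$. So for large $M$ they have a unique solution near this one, which is real and algebraic. As $\xi_1\to0$ and $\xi_{i+1}/\xi_i\to0$, any given nonzero integral linear form in $(1,\xi_1,\dots,\xi_k)$ is nonzero for large $M$.

Let $S$ be the blowup of the points $p_i\in\sC$ with coordinates $\xi_i$, and write $w$ as a word in the generators of $W_k$. If no three of the blown up points are collinear, the quadratic transformation centered at three of them presents $S$ again as the blowup of $k$ distinct smooth points of a cuspidal cubic. At each stage of the word, collinearity of three points means that $\rho$ vanishes on a certain nonzero class. These are finitely many linear conditions of the above kind, so none of them holds for large $M$. We get a contraction $S\to\PP^2$ of curves of classes $w(e_j)$ to distinct points $q_j$.

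This contraction embeds $\sC$ by a line bundle with $\rho=1/\delta$, and $q_j$ is the image of the point with coordinate $\zeta_j/\delta$, by \eqref{eigen}. We can therefore identify the new plane with the old one so that the resulting map $f$ acts on $\sC$ by $\xi\mapsto\delta\xi$. Then $q_j$ has coordinate $\zeta_j$.

The $\zeta_j$ are distinct, and $\zeta_i/\zeta_j$ tends to $m_i'/m_j'\in(1/d,d)$. Hence their classes modulo $\delta^{\mathbb{Z}}$ are distinct, and $f$ has orbit data $(\mathrm{id},\nu)$. Finally $(p_1,p_2,p_3,q_1)$ is a frame, because the sum of three of their coordinates tends to $0$ or to $m_1'/d<1$.
\end{proof}

\begin{rem}\label{generic} $ $
\begin{enumerate}
\item[(i)] Since $M$ is arbitrarily large, for every $n$ the points $x_{i,n}$ and $y_{i,n}$ are regular on a dense open subset of $\cM$.
\item[(ii)] For arbitrary $(\tau,\bn)$, the equations \eqref{eigen} with $\xi_{\tau(i)}=\delta^{n_i}\zeta_i$ express that $1/\delta$ is an eigenvalue on the Picard group. So the entropy on $V(\tau,\bn)$ tends to $\log d$ as $n_{\min}\to\infty$.
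\end{enumerate}
\end{rem}

We fix a large $M$ and introduce some notation.

\medskip
-- Let $\pi\colon X\to\PP^2$ be the blowup of the $N=\sum(\nu_i+1)$ points $x_{i,j}$ at $t_0$. Let $\phi$ be the lift of $f$, let $\ell$ be the class of a line, and put $\lambda=1/\delta$. We still write $\sC$ for the strict transform of the cubic, which is anticanonical. Its fixed points are the cusp and the point $z$ where $\xi=0$.

\medskip
-- Let $E_i$ be the exceptional curve over $p_i$, and put $\cE=\bigcup_i E_i$ and $o_i=E_i\cap\sC$. The curves $\phi^n(E_i)$, for $n\in\mathbb{Z}$ and $1\le i\le k$, are pairwise distinct, since they meet $\sC$ at distinct points.

\medskip
-- We have $\rho(\phi^*L)=\lambda\rho(L)$ on $\Pic(X)$. By standard facts \cite{Ca}, $\lambda$ and $\delta$ are then simple, irrational and Galois conjugate eigenvalues of $\phi^*$. They have nef isotropic eigenclasses $\theta^+$ and $\theta^-$ with $\theta^+\cdot\theta^-=1$, whose orthogonal complement is negative definite. The form $\rho$ is proportional to intersection with $\theta^-$, so $\theta^-\cdot E_i>0$. By Galois conjugation, $\theta^+\cdot E_i>0$ too.

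\subsection{First order deformations}

The spectrum below is studied in \cite[\S3]{Gr}, where the anticanonical exact sequence is used for this purpose. Our eigenvalues differ from those given there by a common factor, which comes from the action of $\phi$ on the two-form identifying $\mathrm{K}_X$ with $\mathcal{O}_X(-\sC)$. This factor matters for us, so we give a full proof.

\begin{pro}\label{spectrum}
The eigenvalues of $\mathrm{d}\phi$ are $\lambda^2,\lambda^3$ at the cusp, and $\delta,\lambda^{N-3}$ at $z$. The eigenvalues of $\phi^*$ on $\mathrm{H}^1(X,\mathrm{T}X)$ are $\delta^4,\dots,\delta^{N-4}$ together with the numbers $\lambda\beta$, where $\beta$ runs through the eigenvalues on $\Pic(X)$ with one copy of $1$ and of $\delta$ removed. In particular $1$ is not an eigenvalue.
\end{pro}

\begin{proof}
Let $\iota\colon\PP^1\to\sC$ be the normalization and put $s=1/\xi$, so that $\phi^*s=\lambda s$. The cotangent space of $X$ at the cusp has basis $s^2,s^3$, which gives the first two eigenvalues. The tangent cone of $\sC$ is the square of the covector $s^3$, so $\phi^*$ acts by $\lambda^6$ on the fiber of $\mathcal{O}_X(-\sC)$ at the cusp. On the fiber at $z$ it acts by the normal eigenvalue $\kappa$. As $\iota^*\mathcal{O}_X(-\sC)$ has degree $N-9$, we get $\lambda^6=\delta^{N-9}\kappa$, that is $\kappa=\lambda^{N-3}$.

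Denote by $\chi$ the alternating trace of $\phi^*$ on cohomology. The Atiyah--Bott formula on $\PP^1$ gives
\[
\chi(\iota^*\mathrm{T}X)=\frac{\lambda+\delta^{N-3}}{1-\delta}+\frac{\delta^2+\delta^3}{1-\lambda}=\lambda+1+\delta+\delta^2-\sum_{j=4}^{N-4}\delta^j .
\]
The quotient $\iota_*\mathcal{O}_{\PP^1}/\mathcal{O}_\sC$ is the line spanned by $s$. Hence $\chi(\mathrm{T}X_{|\sC})$ is obtained by subtracting $\lambda(\delta^2+\delta^3)=\delta+\delta^2$.

Let $\varpi$ be the two-form with a simple pole along $\sC$ and residue $\mathrm{d}\xi$. Contraction with $\varpi$ identifies $\mathrm{T}X(-\sC)$ with $\Omega^1_X$. Since $\phi^*\varpi=\delta\varpi$, we obtain $\chi(\mathrm{T}X(-\sC))=-\lambda\,\mathrm{tr}(\phi^*|\Pic(X))$.

The group $\mathrm{H}^2(X,\mathrm{T}X)$ vanishes as $X$ is rational, and $\mathrm{H}^0(X,\mathrm{T}X)$ vanishes as a frame has been blown up. Therefore
\[
\mathrm{tr}\big(\phi^*|\mathrm{H}^1(X,\mathrm{T}X)\big)=\lambda\,\mathrm{tr}(\phi^*|\Pic(X))-\lambda-1+\sum_{j=4}^{N-4}\delta^j .
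\]
The same computation applies to all iterates of $\phi$, so it determines the spectrum. The last assertion holds because $\delta$ is a simple eigenvalue on $\Pic(X)$.
\end{proof}

Choose an affine chart of $\PP^2$ around each point $p_i(t_0)$, and put $u_i=x_{i,\nu_i}-p_i\in\mathbb{A}^2$.

\begin{cor}\label{etale}
The map $u=(u_1,\dots,u_k)\colon\cM\dashrightarrow\mathbb{A}^{2k}$ is \'etale at $t_0$.
\end{cor}

\begin{proof}
A tangent vector killed by $\mathrm{d}u$ is a first order deformation of $f$ that preserves the orbit relations. Blowing up the points $x_{i,j}$, we get a first order deformation of the pair $(X,\phi)$. Its Kodaira--Spencer class is fixed by $\phi^*$, hence is zero. By the exact sequence
\[
0\to\mathrm{H}^0(\PP^2,\mathrm{T}\PP^2)\to\bigoplus_{i,j}\mathrm{T}_{x_{i,j}}\PP^2\to\mathrm{H}^1(X,\mathrm{T}X)\to0,
\]
the velocities of the $x_{i,j}$ come from a vector field on $\PP^2$. This field vanishes because the frame does not move. The deformed map thus has the same base points as $f$, and is of the form $A\circ f$ where $A$ is an infinitesimal linear map fixing all the $x_{i,j}$. Hence $A=\mathrm{id}$.
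\end{proof}

\subsection{Returns to the exceptional curves}

A point $v$ of $\cE$ \emph{returns forwards} if $\phi^n(v)\in\cE$ for some $n\geq1$, and \emph{returns backwards} if this holds for some $n\leq-1$. Such points are algebraic.

\begin{lem}\label{many}
Fix $i$, $l$ and an arithmetic progression $P$. There is $c>0$ such that $E_i\cap\phi^{-n}(E_l)$ has at least $c\lambda^n$ distinct points for infinitely many positive $n\in P$.
\end{lem}

\begin{proof}
Let $a$ be the common difference of $P$, and let $Z$ be the union of the $N+4$ curves $\phi^{-ja}(E_l)$, $0\leq j\leq N+3$. As $\Pic(X)$ has rank $N+1$, there are three units on $X\setminus Z$ that are multiplicatively independent modulo constants. They are algebraically dependent. This gives a relation $g_1+\dots+g_r=0$ between units whose ratios are nonconstant.

Restrict this relation to the smooth rational curve $\Gamma_n=\phi^n(E_i)$, for $n\in P$ large, and take a minimal vanishing subsum. The theorem of Brownawell and Masser \cite{BM} says that the ratios of the terms of such a sum have degree at most $\binom r2$ times the number of their zeros and poles. So some ratio $g$ of two distinct $g_j$ has degree at most $\binom r2\,\#(\Gamma_n\cap Z)$ on $\Gamma_n$.

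Let $F$ be the class of the pencil without fixed part defined by $g$. The curve $\Gamma_n$ has multiplicity at most one at each base point of the pencil, infinitely near ones included. Hence
\[
\deg g_{|\Gamma_n}=F\cdot\Gamma_n+O(1)=\lambda^n(\theta^+\cdot E_i)(\theta^-\cdot F)+O(1).
\]
The class $F$ is nef, integral and nonzero, so $\theta^-\cdot F>0$ by the Hodge index theorem. Thus one of the sets $E_i\cap\phi^{-n-ja}(E_l)$ has at least $c\lambda^n$ points.
\end{proof}

\begin{pro}\label{finite}
The set $\mathcal{B}$ of points of $\cE$ that return both forwards and backwards is finite.
\end{pro}

\begin{proof}
Let $K$ be a number field of definition of $t_0$, so that $\mathcal{B}$ is stable under $\mathrm{Gal}(\overline K/K)$. Suppose that $\mathcal{B}\cap E_i$ contains infinitely many distinct Galois orbits $S_1,S_2,\dots$ Their forward return times tend to infinity, since each set $E_i\cap\phi^{-n}(\cE)$ is finite. Let $\psi_m$ be the restriction of $\pi\circ\phi^m$ to $E_i\simeq\PP^1$. Its degree $d_m$ is comparable to $\lambda^m$.

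\medskip
\underline{\textit{The orbits $S_n$ equidistribute}}

\smallskip
Choose Weil heights $h_L$ on $X$ depending linearly on $L\in\Pic(X)\otimes\mathbb{R}$. As in \cite{Ka}, Tate's limit gives functions $\hat h^\pm=h_{\theta^\pm}+O(1)$ with $\hat h^\pm\circ\phi=\lambda^{\pm1}\hat h^\pm$. On each $E_l$ they are positive multiples of $h$, up to bounded terms. If $v$ and $\phi^n(v)$ both lie in $\cE$, it follows that
\[
\lambda^n|\hat h^+(v)|\leq C\big(\lambda^{-n}|\hat h^-(v)|+1\big)\leq C'\big(\lambda^{-n}|\hat h^+(v)|+1\big).
\]
So $\hat h^+$ tends to zero on the $S_n$, and $h$ is bounded on them. The powers $\phi^{*m}$, $m\ge0$, are bounded on the hyperplane orthogonal to $\theta^-$. Hence, for $v\in E_i$,
\[
h(\psi_m(v))=(\ell\cdot\theta^-)\,\lambda^m\hat h^+(v)+O(m+1+h(v)).
\]
By Proposition \ref{small}, the $S_n$ equidistribute towards $\mu=\lim\psi_m^*\omega/d_m$.

\medskip
\underline{\textit{The unstable manifold of $z$ is not algebraic}}

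\smallskip
By Proposition \ref{spectrum}, $z$ is a saddle point with stable manifold $\sC^{\mathrm{reg}}$. Let $\Gamma\neq\sC$ be an invariant irreducible curve through $z$, and let $e$ be the degree of $\pi(\Gamma)$. The multiplicity $b_l$ of $\pi(\Gamma)$ at $x_{l,j}$ does not depend on $j$. The equality $\Gamma\cdot\phi^*\ell=e$ reads $(d-1)e=\sum m_lb_l$, so $e\leq\sum b_l$. Then
\[
\Gamma\cdot\sC=3e-\sum(\nu_l+1)b_l\leq0 ,
\]
which is absurd since both curves contain $z$.

\medskip
\underline{\textit{The measure $\mu$ charges every neighborhood of $o_i$}}

\smallskip
This step is modelled on an argument of Dinh and Sibony \cite{DS}. Choose smooth forms $\omega_L$ representing the classes $L$ and depending linearly on $L$, with $\omega_\ell=\pi^*\omega$. For a holomorphic map $\gamma$ from a neighborhood of the closed unit disc to $X$, put
\[
T_L(\gamma)=\int_{|s|<1}\log(1/|s|)\,\gamma^*\omega_L .
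\]
By Jensen's formula, $T_L(\phi\circ\gamma)=T_{\phi^*L}(\gamma)+O(\|L\|)$ uniformly in $\gamma$. Hence $\hat T(\gamma)=\lim\lambda^{-m}T_{\theta^+}(\phi^m\circ\gamma)$ exists and is continuous in $\gamma$. It satisfies $\hat T(\phi\circ\gamma)=\lambda\hat T(\gamma)$ and
\begin{equation}\label{jensen}
T_L(\phi^m\circ\gamma)=(L\cdot\theta^-)\,\lambda^m\,\hat T(\gamma)+O_{\gamma,L}(m+1).
\end{equation}

Parametrize the unstable manifold of $z$ by $\gamma_u\colon\mathbb{C}\to X$, with $\phi(\gamma_u(s))=\gamma_u(\kappa s)$. If $\hat T(\gamma_u)=0$, then \eqref{jensen} with $L$ ample shows that the Nevanlinna characteristic of $\gamma_u$ is $O(\log r)$. Then $\gamma_u$ is algebraic, which we have excluded. So $\hat T(\gamma_u)>0$.

Let $\Delta$ be an open neighborhood of $o_i$ in $E_i$. It is transverse to the stable manifold of $z$. By the inclination lemma and the continuity of $\hat T$, it contains an embedded closed disc $\gamma$ with $\hat T(\gamma)>0$. Put $\gamma_r(s)=\gamma(rs)$. By continuity again, $\hat T(\gamma_r)<\hat T(\gamma)$ for some small $r>0$. Then \eqref{jensen} gives, for large $m$,
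\[
\log(1/r)\int_{\gamma}\psi_m^*\omega\;\geq\; T_\ell(\phi^m\circ\gamma)-T_\ell(\phi^m\circ\gamma_r)\;\geq\; c\lambda^m .
\]
Thus $\mu(\Delta)>0$.

\medskip
\underline{\textit{Conclusion}}

\smallskip
The backward orbit of $o_i$ avoids $\cE$ and converges to the cusp. The cusp is attracting for $\phi^{-1}$ and does not lie on $\cE$. So if $\Delta$ is small, none of its points returns backwards. Then $\Delta$ meets no $S_n$, and this contradicts $\mu(\Delta)>0$.
\end{proof}

A \emph{passage of length $n$ from $E_i$ to $E_l$} is a point $v\in E_i$ whose first return to $\cE$ occurs at time $n$ and lies on $E_l$. We call $\phi^n(v)$ its \emph{end}. The passage is \emph{good} if $v\notin\mathcal{B}$. An end returns backwards, so it is never a good passage.

\begin{cor}\label{passages}
Fix $i$, $l$ and an arithmetic progression $P$. For infinitely many $n\in P$, there are at least $c\lambda^n$ good passages of length $n$ from $E_i$ to $E_l$.
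\end{cor}

\begin{proof}
If $v\in E_i\cap\phi^{-n}(E_l)$ is not a good passage of length $n$, then either $v$ or its first return lies in $\mathcal{B}$. The first return map is injective, so this removes at most $2\,\#\mathcal{B}$ points from those of Lemma \ref{many}.
\end{proof}

\section{Construction of automorphisms by reduction modulo a prime}\label{padic}

\subsection{Breaking the orbit relations}

Fix $b\in(1,d)$, and take $M$ so large that $\lambda>b$. By Corollary \ref{passages} we can choose the following pairwise distinct good passages:
\begin{enumerate}
\item[(a)] for each $i$, a passage $v_i$ from $E_i$ to $E_i$;
\item[(b)] for some $n$, a set $\mathcal{A}$ of at least $b^n$ passages of length $n$ from $E_1$ to $E_1$, and one more passage from $E_1$ to $E_1$ whose length is prime to $n$;
\item[(c)] for each $l$, a passage from $E_l$ to $E_1$ and a passage from $E_1$ to $E_l$.
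\end{enumerate}

Over a Zariski neighborhood of $t_0$ we define two families of surfaces. The family $X^-$ is the blowup of the plane at all the $x_{i,j}$ with $j\leq\nu_i$. The family $X^+$ is the blowup at the $x_{i,j}$ with $j<\nu_i$ and at the $p_i$. Both have fiber $X$ at $t_0$, and they are identified with each other away from the exceptional curves over $p_i$ and $x_{i,\nu_i}$. The map $f$ lifts to an isomorphism $X^+\to X^-$, which is $\phi$ at $t_0$.

We choose the affine chart around $p_i$ so that $v_i$ is the direction $(1,0)$. Let $\mathcal{S}$ be the space obtained from our neighborhood by the base change $u_i=\epsilon_i\,(1,\sigma_i)$. By Corollary \ref{etale} it is smooth, with \'etale coordinates $(\epsilon,\sigma)$, and near the origin $\{\epsilon=0\}$ is an open subset of $E_1\times\dots\times E_k$.

Let $K$ be a number field over which these objects, the points of $\mathcal{B}$ and the chosen passages are defined. We spread everything out over a localization of $\mathcal{O}_K$, and we fix a prime $\fp$, of residue characteristic $p$, such that:
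\begin{enumerate}
\item[--] the above constructions have good reduction along $t_0$, and $u$ stays \'etale there;
\item[--] the chosen passages keep their lengths;
\item[--] reduction is injective on the finite set formed by $\mathcal{B}$, the chosen passages and their ends.
\end{enumerate}
Reduction is denoted by a bar, and $\bar s$ is the closed point of $\mathcal{S}$ over $\bar t_0$ where $\epsilon=\sigma=0$. Intersection numbers are preserved by reduction, so $\bar\phi^j(\bar E_i)\neq\bar E_l$ for $j\neq0$.

Every point of $\bar X(\overline{\mathbb{F}}_p)$ is periodic. Hence the first return map $\mathcal{R}$ is a bijection of $\bar\cE(\overline{\mathbb{F}}_p)$. Define $l(i)$ by $\mathcal{R}^{-1}(\bar v_i)\in\bar E_{l(i)}$. By the choice of $\fp$, no $\mathcal{R}(\bar v_i)$ is equal to a $\bar v_l$. Therefore no $\mathcal{R}^{-1}(\bar v_i)$ is equal to a $\bar v_l$ either.

For $a\in\bar E_l$, choose a basis $(\mathbf{e},\mathbf{e}')$ of the affine plane such that $\mathbf{e}$ lifts the direction $a$, and put $\mathbf{e}_a(\varsigma)=\mathbf{e}+\varsigma\mathbf{e}'$. A point of $X^+$ near $a$ has coordinates $(\eta,\varsigma)$ if it lies over $p_l+\eta\,\mathbf{e}_a(\varsigma)$. For $X^-$ we use $x_{l,\nu_l}+\eta\,\mathbf{e}_a(\varsigma)$ instead. We call $\eta$ the \emph{normal coordinate}. Orbits are governed by two rules.

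\medskip
\underline{\textit{Transport.}} If $a$ first returns at time $j$, then $f^j$ induces an isomorphism from the germ of $X^+$ at $a$ to the germ of $X^-$ at $\mathcal{R}(a)$, equal to $\phi^j$ over $t_0$. Indeed, $X^+$ and $X^-$ are identified at all intermediate points.

\medskip
\underline{\textit{Junction.}} Let $a',a\in\bar E_l$ be such that $a'$, $a$ and $\bar v_l$ are pairwise distinct. A point $(\eta',\varsigma')$ of $X^-$ near $a'$ and a point $(\eta,\varsigma)$ of $X^+$ near $a$ lie over the same point of the plane if and only if
\[
\epsilon_l\,(1,\sigma_l)+\eta'\,\mathbf{e}_{a'}(\varsigma')=\eta\,\mathbf{e}_a(\varsigma).
\]
By Cramer's rule this is equivalent to two equations
\begin{equation}\label{junction}
\eta'=U'\epsilon_l,\qquad\eta=U\epsilon_l ,
\end{equation}
where $U$ and $U'$ are units in the variables $\sigma_l,\varsigma,\varsigma'$. Their residues satisfy $(1,0)+\bar U'\bar{\mathbf{e}}_{a'}=\bar U\bar{\mathbf{e}}_a$. So $a\mapsto\bar U'$ is injective for fixed $a'$, and $a'\mapsto\bar U$ is injective for fixed $a$.

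\subsection{The first and the last return}

Over $\mathcal{S}$, the point $x_{i,\nu_i}$ lifts to the section $z_i^+$ of $X^+$ with coordinates $(\epsilon_i,\sigma_i)$ at $\bar v_i$. The point $p_i$ lifts to the section $z_i^-$ of $X^-$ with coordinates $(-\epsilon_i,\sigma_i)$. Let $\eta_i^+$ be the normal coordinate of the image of $z_i^+$ under transport, and let $\eta_i^-$ be that of the preimage of $z_i^-$. We shrink $\mathcal{S}$ around $\bar s$ so that these functions are regular.

On $\{\epsilon=0\}$, the function $\eta_i^\pm$ depends only on $\sigma_i$, and it is nonzero modulo $\fp$. Its zeros are points of $E_i$ that return forwards (for $+$) or backwards (for $-$).

\begin{lem}\label{dimension}
Let $\mathfrak{Z}\subset\mathcal{S}\times\mathbb{A}^{2k}$ be defined by the equations
\[
\eta_i^+=c_i^+\epsilon_i,\qquad\eta_i^-=c_i^-\epsilon_{l(i)}\qquad(1\leq i\leq k),
\]
and put $\Pi=\{\bar s\}\times\mathbb{A}^{2k}\subset\mathfrak{Z}$. There is an open subset $\mathfrak{Z}^\circ$ of $\mathfrak{Z}$, meeting $\Pi$, in which the zero locus of $\fp$ and the zero locus of each $\epsilon_i$ coincide with $\Pi$ as sets.
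\end{lem}

\begin{proof}
We use absolute dimensions, so that $\dim\mathcal{S}=2k+1$. Let $\mathfrak{Z}'$ be an irreducible component of $\mathfrak{Z}$ containing $\Pi$. Its dimension is at least $2k+1$. Let $I$ be the set of indices $i$ such that $\epsilon_i$ vanishes on $\mathfrak{Z}'$.

For $i\notin I$ we have $c_i^+=\eta_i^+/\epsilon_i$ on $\mathfrak{Z}'$. So the closure of the image of $\mathfrak{Z}'$ in $\mathcal{S}\times\mathbb{A}^k$, obtained by forgetting $c^+$, has dimension at least $2k+1-\#I$. It contains $\{\bar s\}\times\mathbb{A}^k$. Cutting it by the $k-\#I$ equations $\epsilon_i=0$, $i\notin I$, we find an irreducible subset of dimension at least $k+1$ that contains $\{\bar s\}\times\mathbb{A}^k$. The closure $\mathfrak{C}$ of its image in $\mathcal{S}$ has dimension at least one and passes through $\bar s$.

On $\mathfrak{C}$, all $\epsilon_i$ and all $\eta_i^-$ vanish, and so do the $\eta_i^+$ for $i\in I$. Modulo $\fp$, the point $\bar s$ is an isolated solution of $\epsilon=\eta^-=0$. Hence $\mathfrak{C}$ is a horizontal curve, and $\mathfrak{Z}'$ is horizontal too. The generic point of $\mathfrak{C}$ is an algebraic point $(v_1',\dots,v'_k)$ of $\prod E_i$ with the same reduction as $(v_1,\dots,v_k)$. If $i\in I$, then $v_i'\in\mathcal{B}$, which contradicts the choice of $\fp$. So $I$ is empty.

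It follows that $\mathfrak{Z}'$ is birational to $\mathcal{S}$. The zero loci of $\fp$ and of the $\epsilon_i$ in $\mathfrak{Z}'$ then have pure dimension $2k$, and $\Pi$ is a component of each of them. It remains to remove their other components, and the components of $\mathfrak{Z}$ that do not contain $\Pi$.
\end{proof}

\subsection{Itineraries}

An \emph{itinerary from $i$ to $i'$} is a sequence $a_0,\dots,a_r$ in $\bar\cE(\overline{\mathbb{F}}_p)$, with $r\geq2$, such that:
\begin{enumerate}
\item[--] $a_0=\bar v_i$ and $\mathcal{R}(a_r)=\bar v_{i'}$;
\item[--] for $1\leq j\leq r$, the points $\mathcal{R}(a_{j-1})$ and $a_j$ lie on the same curve $\bar E_l$, and $\mathcal{R}(a_{j-1})$, $a_j$, $\bar v_l$ are pairwise distinct.
\end{enumerate}
Its \emph{length} is the sum of the return times of the $a_j$. Let $\bar c_i^+$ be the residue of $U'$ at the first junction, and let $\bar c_{i'}^-$ be the residue of $U$ at the last one. A family of $k$ itineraries, going from $i$ to $\tau(i)$ for $1\le i\le k$, thus defines a point $(\bar c^+,\bar c^-)$ of $\Pi$. We say that the family is \emph{general} if this point lies in $\mathfrak{Z}^\circ$.

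\begin{pro}\label{lift}
The number of general families of itineraries from $i$ to $\tau(i)$, of lengths $n_i-\nu_i$, is at most $\#\,\Rig(\tau,\bn)$.
\end{pro}

\begin{proof}
Let $\mathfrak{o}$ be the ring of integers of the completed maximal unramified extension of $K_\fp$, and fix a general family. For the itinerary $a_0,\dots,a_r$ from $i$ to $\tau(i)$, we look for points $z_0,\dots,z_r$ of $X^+$ reducing to $a_0,\dots,a_r$. We take $z_0=z_i^+$, and we take for $z_r$ the preimage of $z^-_{\tau(i)}$ under transport. The coordinates of $z_1,\dots,z_{r-1}$ are unknowns. For $1\leq j\leq r$, we impose the junction equations \eqref{junction} between the transport of $z_{j-1}$ and $z_j$.

Counting $\epsilon_i$ and $\sigma_i$, this itinerary contributes $2r$ unknowns and $2r$ equations. Let $A$ be the quotient of the power series ring over $\mathfrak{o}$ in all the unknowns by all the equations. The equations lie in the maximal ideal, so $\dim A\geq1$.

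The first and last junctions define a morphism $\mathrm{Spec}\,A\to\mathfrak{Z}^\circ$, with $c_i^+\mapsto U'$ and $c^-_{\tau(i)}\mapsto U$. Let $\mathfrak{q}$ be a prime of $A$ that contains $\fp$ or some $\epsilon_i$. By Lemma \ref{dimension}, $\mathfrak{q}$ contains $\fp$ and all the $\epsilon_i$ and $\sigma_i$. By \eqref{junction}, modulo $\mathfrak{q}$ each $z_j$ lies on $\bar\cE$, and so does its transport. A nontrivial iterate of $\bar\phi$ maps no $\bar E_l$ into $\bar\cE$, so $z_j=a_j$ modulo $\mathfrak{q}$. Thus $\mathfrak{q}$ is the maximal ideal.

Consequently $A$ is finite over $\mathfrak{o}$, and it has a point in characteristic zero at which all $\epsilon_i$ are nonzero. Let $t$ be the corresponding point of $\cM$.

All normal coordinates are nonzero at $t$, so no $z_j$ lies over a point of $\Ind(f)$. At the intermediate times the orbit reduces to a point outside $\bar\cE$, so it avoids $\Ind(f)$ as well. The junction equations then say that the orbit of $x_{i,\nu_i}$ passes successively through the images of $z_0,\dots,z_r$, and reaches $p_{\tau(i)}$ after $n_i-\nu_i$ steps. Hence $t\in V(\tau,\bn)$.

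The itineraries can be read from $t$, by lifting the orbits to $X^+$ and reducing. So distinct families give distinct parameters. Finally, any point of $V(\tau,\bn)$ that is $p$-adically close enough to $t$ has the same itineraries, and therefore comes from one of the finitely many points of $A$. This shows that $t$ is isolated in $V(\tau,\bn)$.
\end{proof}

\begin{thm}\label{lower}
For every $b\in(1,d)$, we have $\#\,\Rig(\tau,\bn)\geq b^{|\bn|}$ as soon as $n_{\min}$ is large enough.
\end{thm}

\begin{proof}
We fix once and for all a beginning and an ending for each index $i$.

The beginning consists of $\bar v_i$, then a point $a_1\in\bar E_i$, then the passage of (c) from the curve containing $\mathcal{R}(a_1)$ to $\bar E_1$. The ending consists of a passage of (c) from $\bar E_1$ to some $\bar E_l$, then a point $a\in\bar E_l$ with $\mathcal{R}(a)\in\bar E_{l(i)}$, then $\mathcal{R}^{-1}(\bar v_i)$.

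As $\mathcal{R}$ is a bijection, all but finitely many choices of $a_1\in\bar E_i$ and of $\mathcal{R}(a)\in\bar E_{l(i)}$ satisfy the conditions defining an itinerary. The residues $\bar c_i^+$ and $\bar c_i^-$ are injective functions of these two points. A product of infinite sets is Zariski dense, so we can arrange that $(\bar c^+,\bar c^-)\in\mathfrak{Z}^\circ$.

Between the beginning for $i$ and the ending for $\tau(i)$ we may insert any word in the passages of (b). We adjust the length modulo $n$ with fewer than $n$ copies of the extra passage, and we fill the rest with arbitrary elements of $\mathcal{A}$. If $n_i$ is large, this gives at least $c\,b^{n_i}$ itineraries of length $n_i-\nu_i$. By Proposition \ref{lift}, $\#\,\Rig(\tau,\bn)\geq c\,b^{|\bn|}$. The constant disappears if we apply this with a slightly larger $b$.
\end{proof}

\section{Heights and degrees of the marked orbits}\label{heights}

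\subsection{The loss near indeterminacy points}

Let $Y\subset\PP^r$ be a projective closure of $\cM$ over $\mathbb{Q}$. After a Veronese embedding, we can assume that $\cM^\circ=Y\cap\mathbb{A}^r$ is contained in any prescribed dense open subset of $\cM$. We take it so small that $f$, $f^{-1}$ and the marked points have homogeneous lifts with coefficients regular on $\cM^\circ$. The lifts of $f$ and $f^{-1}$ are denoted by $F$ and $G$.

For each choice of one coordinate of every vector $x\wedge p_l$, the product of these $k$ linear forms in $x$ vanishes at the zeros of $F$. By the Nullstellensatz over $\mathbb{Q}(\cM)$, a power of this product, with some exponent $e\geq d$, lies in the ideal generated by the components of $F$. We also require the coefficients of these finitely many identities to be regular on $\cM^\circ$.

In this subsection $t$ is a point of $\cM^\circ$ with values in a number field, or in the function field of a complex curve. We put $\tilde h(t)=h(t)+1$ in the first case and $\tilde h(t)=h(t)$ in the second. At each place $v$, all the above coefficients are bounded by $\exp(\beta_v)$, where $\beta_v\geq0$ and the weighted sum of the $\beta_v$ is at most $C\tilde h(t)$.

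For distinct points $x,y$ of $\PP^2$, put $\mathrm{dist}_v(x,y)=\|x\wedge y\|_v/\|x\|_v\|y\|_v$. The weighted sum of the numbers $-\log\mathrm{dist}_v(x,y)$ is
\[
g(x,y)=h(x)+h(y)-h(x\wedge y)\leq h(x)+h(y).
\]

\begin{lem}\label{local} $ $
\begin{enumerate}
\item[(i)] If $x\notin\Ind(f)$, then
\[
-C\sum_l g(x,p_l)-C\tilde h(t)\;\leq\; h(f(x))-d\,h(x)\;\leq\; C\tilde h(t).
\]
\item[(ii)] If $x$ and $y$ are distinct points outside $\Exc(f^{-1})$, then
\[
g(x,y)\leq g(f^{-1}(x),f^{-1}(y))+d\,h(y)+C\tilde h(t).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The upper bound in (i) is standard. For the lower bound, the Nullstellensatz identities give at each place
\[
\prod_l\|x\wedge p_l\|_v^e\leq \exp(C\beta_v)\,\|x\|_v^{ek-d}\,\|F(x)\|_v .
\]
Summing over the places, we get
\[
h(f(x))\geq d\,h(x)-e\sum_l\big(h(x)-h(x\wedge p_l)\big)-C\tilde h(t),
\]
and $h(x)-h(x\wedge p_l)\leq g(x,p_l)$.

For (ii), fix $v$ and choose lifts of norm one such that $\|x-y\|_v$ is at most $\mathrm{dist}_v(x,y)$, or twice this number if $v$ is archimedean. Since $G(x)\wedge G(y)=G(x)\wedge(G(y)-G(x))$, we have
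\[
\mathrm{dist}_v(f^{-1}(x),f^{-1}(y))\leq\frac{\|G(y)-G(x)\|_v}{\|G(y)\|_v}\leq \exp(C\beta_v)\,\mathrm{dist}_v(x,y)\,\frac{\|y\|_v^d}{\|G(y)\|_v}\cdot
\]
The last expression does not depend on the lifts. We sum over the places and use $h(f^{-1}(y))\geq0$.
\end{proof}

The point of (ii) is that the error term does not involve $h(x)$.

\begin{pro}\label{loss}
Let $0\leq s\leq j$. Assume that $x_{i,j+1}$ and all the $y_{l,s}$ are regular. Then
\[
\big|h(x_{i,j+1})-d\,h(x_{i,j})\big|\leq C\,(d^{\,j-s}+d^{\,s})\,\tilde h(t).
\]
The same holds with the roles of $x$ and $y$ exchanged.
\end{pro}

\begin{proof}
By the upper bound in Lemma \ref{local} (i), applied to $f$ and $f^{-1}$, the heights of $x_{i,a}$ and $y_{l,a}$ are at most $Cd^a\tilde h(t)$. The points $x_{i,j}$ and $p_l$ are distinct, and we apply Lemma \ref{local} (ii) to them $s$ times. This gives
\[
g(x_{i,j},p_l)\leq g(x_{i,j-s},y_{l,s})+\sum_{a<s}\big(d\,h(y_{l,a})+C\tilde h(t)\big)\leq C(d^{\,j-s}+d^{\,s})\,\tilde h(t).
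\]
We conclude by Lemma \ref{local} (i).
\end{proof}

\begin{cor}\label{smallness}
If $t$ is an algebraic point of $V(\tau,\bn)\cap\cM^\circ$ and $m\leq n_{\min}$, then
\[
d^{-m}\sum_i\big(h(x_{i,m})+h(y_{i,m})\big)\leq C\big(d^{-m/2}+n_{\max}\,d^{-n_{\min}}\big)\,(h(t)+1).
\]
\end{cor}

\begin{proof}
By Lemma \ref{orbit}, we can apply Proposition \ref{loss} for $m\leq j<n_i$ with $s=\min(\lfloor j/2\rfloor,n_{\min})$. The difference between $d^{-j-1}h(x_{i,j+1})$ and $d^{-j}h(x_{i,j})$ is then at most $Cd^{-s}\tilde h(t)$. We sum over $j$, and use that $x_{i,n_i}=p_{\tau(i)}$ has height at most $C\tilde h(t)$. The backward orbits are treated in the same way.
\end{proof}

\subsection{Degrees}

Let $\alpha$ run through the $2k$ marked points. We denote by $D_{\alpha,j}$ the free class $[x_{i,j}]$ if $\alpha=q_i$, and the free class $[y_{i,j}]$ if $\alpha=p_i$. For two homogeneous polynomials of the same degree in free classes, we write $P\preceq P'$ if $P\cdot\Omega\leq P'\cdot\Omega$ for every product $\Omega$ of free classes of complementary degree.

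\begin{lem}\label{degrees}
We have
\[
D_{\alpha,j}\preceq Cd^{\,j}H,\qquad\pm(D_{\alpha,j+1}-dD_{\alpha,j})\preceq Cd^{\,j/2}H,\qquad D_{\alpha,j}^2\preceq Cd^{\,j}H^2 .
\]
\end{lem}

\begin{proof}
By Bertini's theorem, a product of $2k-1$ free classes is represented on a smooth model by a smooth curve with no component in a given proper closed subset. Each component is a point of $\cM^\circ$ over its function field, and heights are then degrees. So the first two inequalities follow from Remark \ref{generic} (i), Lemma \ref{local} and Proposition \ref{loss} with $s=\lfloor j/2\rfloor$.

For the third one, assume that $\alpha=q_i$. Represent a product of $2k-2$ free classes by a general smooth surface $\Sigma$, and let $o$ be a general point of $\PP^2$. The number $D_{\alpha,j+1}^2\cdot\Sigma$ counts the points of $\Sigma$ where $x_{i,j+1}=o$. At these points $x_{i,j+1}$ is regular, so they are isolated solutions of $x_{i,j}=f^{-1}(o)$. The map $t\mapsto f^{-1}(o)$ is given by polynomials of bounded degree in $t$. By \eqref{bezout},
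\[
D_{\alpha,j+1}^2\preceq D_{\alpha,j}^2+C\,D_{\alpha,j}H+C\,H^2\preceq D_{\alpha,j}^2+Cd^{\,j}H^2,
\]
and the result follows by induction.
\end{proof}

Changing one index at a time and using the first two inequalities, we see that there is a number $\mathrm{v}\geq0$ such that
\begin{equation}\label{volume}
\prod_\alpha d^{-j_\alpha}D_{\alpha,j_\alpha}=\mathrm{v}+O\big(d^{-\min_\alpha j_\alpha/2}\big).
\end{equation}
In particular the mass of $\mu_m$ tends to $\mathrm{v}$.

\begin{pro}\label{upper} $ $
\begin{enumerate}
\item[(i)] $\#\,\Rig(\tau,\bn)\leq\big(\mathrm{v}+Cd^{-n_{\min}/4}\big)\,d^{|\bn|}$.
\item[(ii)] Any hypersurface of degree $e$ in $\PP^r$ that does not contain $Y$ contains at most $Ce\,d^{|\bn|-n_{\min}/2}$ points of $\Rig(\tau,\bn)$.
\item[(iii)] $\mathrm{v}>0$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $a_i=\lfloor n_i/2\rfloor$ and $b_i=n_i-a_i$. Let $\mathcal{U}\subset\cM$ be the open set where all $x_{i,a_i}$ and $y_{\tau(i),b_i}$ are regular. By Lemma \ref{orbit}, $V(\tau,\bn)$ is the subset of $\mathcal{U}$ defined by the equations $x_{i,a_i}=y_{\tau(i),b_i}$. We work on the closure of the graph of these $2k$ maps, which contains $\mathcal{U}$. Let $A_i$ and $B_i$ be the corresponding free classes.

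\smallskip
(i) By \eqref{bezout}, $\#\,\Rig(\tau,\bn)\leq\prod_i(A_i^2+A_iB_i+B_i^2)$. The term $\prod A_iB_i$ is given by \eqref{volume}. Every other term contains a square, so it is $O(d^{|\bn|-n_{\min}/2})$ by Lemma \ref{degrees}.

\smallskip
(ii) Let $o,o'$ be general points of $\PP^2$. Near the points of $\Rig(\tau,\bn)$, the equation $x=y$ is equivalent to $\det(x,y,o)=\det(x,y,o')=0$. This gives $2k$ sections of nef line bundles $P_1,\dots,P_{2k}$, each class $A_i+B_i$ occurring twice.

Start from the pullback of the hypersurface, which has pure dimension $2k-1$, and take these sections in order. At each step, cut every irreducible piece by the section, unless the section vanishes on that piece, in which case skip it. An isolated common zero is a piece of dimension zero, so it is obtained with exactly one skip. By nefness, the number of points obtained by skipping the $j$-th section is at most $eH\cdot\prod_{j'\neq j}P_{j'}$. We conclude with $A_i+B_i\preceq Cd^{\,n_i/2}H$.

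\smallskip
(iii) Take all $n_i$ equal to $n$. If $\mathrm{v}=0$, then (i) gives $\#\,\Rig(\tau,\bn)\leq Cd^{(k-1/4)n}$. This contradicts Theorem \ref{lower} for $b$ close to $d$.
\end{proof}

Theorem \ref{A} is now proved.

\section{Equidistribution}\label{conclusion}

Let $\psi_m\colon Y\dashrightarrow(\PP^2)^{2k}$ be the map $(x_{i,m},y_{i,m})_{i}$, followed by the Segre embedding. We put $L_m=d^{-m}[\psi_m]$ and $h_m=d^{-m}h\circ\psi_m$. By Lemma \ref{degrees} and \eqref{volume},
\begin{equation}\label{L}
L_m\preceq CH,\qquad L_m^{2k}\longrightarrow(2k)!\,\mathrm{v}>0 .
\end{equation}
Besides, $(d^{-m}\psi_m^*\omega)^{2k}$ is the sum of $(2k)!\,\mu_m$ and of a positive measure of mass $O(d^{-m})$, since each remaining term contains a square.

\begin{pro}\label{bounded}
There are a dense open subset $\cM'\subset\cM^\circ$ defined over $\mathbb{Q}$ and a constant $B$ with the following property. If $n_{\max}\,d^{-n_{\min}}$ is small enough, then $h\leq B$ on the algebraic points of $V(\tau,\bn)\cap\cM'$.
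\end{pro}

\begin{proof}
By \eqref{L} there is a rational number $\eta>0$ such that $L_m^{2k}>2k\,\eta\,L_m^{2k-1}H$ for all large $m$. By Siu's criterion \cite[Thm.~2.2.15]{La}, $L_m-\eta H$ is then big. Hence $h_m\geq\eta h-C_m$ on a dense open subset defined over $\mathbb{Q}$.

Let $C$ be the constant of Corollary \ref{smallness}. Fix $m$ with $Cd^{-m/2}\leq\eta/4$, and let $\cM'$ be the corresponding open set. If $n_{\max}d^{-n_{\min}}$ is small, then $n_{\min}\geq m$, and the corollary gives $\eta h(t)-C_m\leq\frac{\eta}{2}(h(t)+1)$.
\end{proof}

\begin{thm}\label{equi}
The measures $\mu_m$ converge weakly to a measure $\bif$ of mass $\mathrm{v}>0$ on $\cM(\mathbb{C})$, which gives no mass to proper algebraic subsets. Along any sequence of orbit data with $|\bn|\to\infty$ and $n_{\min}\geq\varepsilon|\bn|$, the uniform probability measures on $\Rig(\tau,\bn)$ converge weakly to $\bif/\mathrm{v}$.
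\end{thm}

\begin{proof}
Fix such a sequence, and choose $b$ with $d^{1-\varepsilon/2}<b<d$. By Theorem \ref{lower} and Proposition \ref{upper} (ii), the proportion of points of $\Rig(\tau,\bn)$ on a hypersurface section of $Y$ of degree $e$ is at most
\begin{equation}\label{proportion}
Ce\,\big(d^{1-\varepsilon/2}/b\big)^{|\bn|},
\end{equation}
which tends to zero. We may therefore replace $\Rig(\tau,\bn)$ by the Galois-stable set $S_\bn=\Rig(\tau,\bn)\cap\cM'$.

By Proposition \ref{bounded} we have $h\leq B$ on $S_\bn$ for $|\bn|$ large. Corollary \ref{smallness} then gives $\limsup\max_{S_\bn}h_m\leq Cd^{-m/2}$. Together with \eqref{L} and \eqref{proportion}, this shows that Proposition \ref{small} applies. So the uniform measures on $S_\bn$ and the measures $\mu_m/\mathrm{v}$ converge on $Y(\mathbb{C})$ to the same probability measure $\mu$. We put $\bif=\mathrm{v}\mu$.

It remains to prove that $\mu$ gives no mass to hypersurface sections, of any degree $e$. This will show in particular that $\mu$ is carried by $\cM(\mathbb{C})$. Let $P_1,\dots,P_R$ be forms with integer coefficients giving a basis of the forms of degree $e$ on $Y$. On $Y(\mathbb{C})^R$, consider the function
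\[
\Lambda(t_1,\dots,t_R)=-\log\frac{|\det(P_i(t_j))|}{\prod_j\|t_j\|^e}\cdot
\]
It is lower semicontinuous and bounded below.

Choose $t_1,\dots,t_R$ one after the other in $S_\bn$. If the first columns of the matrix are independent, the next column depends on them only if the new point lies on a certain hypersurface section of degree $e$. By \eqref{proportion}, the proportion of tuples with $\Lambda=+\infty$ tends to zero. The remaining tuples form a Galois-stable set. By the product formula, the mean of $\Lambda$ over this set is at most $eRB$. Hence $\Lambda$ is integrable with respect to $\mu^{\otimes R}$.

If $Z$ is a hypersurface section of degree $e$, then $\Lambda=+\infty$ on $Z^R$. Therefore $\mu(Z)=0$.
\end{proof}

\appendix
\section{Equidistribution of small points}\label{app}

We prove Proposition \ref{small}. The argument is Yuan's variational method \cite{Yu}, with the uniform error terms of \cite{Ku} and \cite{Ga}. We include it because the convergence of the approximating measures, which is a hypothesis in \cite{Ga}, is part of the conclusion that we need.

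We use the following consequence of Yuan's inequality \cite[Thm.~2.2]{Yu} and of Minkowski's theorem (\emph{see} \cite[\S1]{Ga}). Let $\bar A$ and $\bar B$ be nef hermitian $\mathbb{Q}$-line bundles on a model of a projective variety of dimension $D$, and assume that $A-B$ is nef and big. Normalize arithmetic intersection numbers by $[K:\mathbb{Q}]$. Then for every $\varepsilon>0$, outside a proper closed subset,
\begin{equation}\label{yuan}
h_{\bar A-\bar B}\;\geq\;\frac{\bar A^{D+1}-(D+1)\,\bar A^D\bar B}{(D+1)\,(A-B)^D}-\varepsilon .
\end{equation}

\begin{proof}[Proof of Proposition \ref{small}]
Enlarging $K$, we can assume that it is not real. We work on a resolution of the graph of $\psi_m$. Let $\bar L$ and $\bar H$ be the nef hermitian bundles obtained from $L_m$ and $H$ with the Fubini--Study metrics. Their heights are $h_m$ and $h$. Put $\varepsilon_m=1/m+\limsup_n\max_{S_n}h_m$. Let $\nu_n$ be the uniform probability measure on $S_n$, and put $\mu_m'=(\psi_m^*\omega)^D/[\psi_m]^D$.

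For a smooth real function $\varphi$ on $\PP^r(\mathbb{C})$, let $\bar{\mathcal{O}}(\varphi)$ be the trivial bundle whose metric is twisted by a multiple of $\varphi$ at the given place. We normalize it so that its mean height on $S_n$ is $\nu_n(\varphi)$. Then $\bar L^D\cdot\bar{\mathcal{O}}(\varphi)=L_m^D\,\mu'_m(\varphi)$. After scaling $\varphi$, the bundles
\[
\bar H_0=\bar H+\bar{\mathcal{O}}(1)\qquad\text{and}\qquad\bar H_1=\bar H_0+\bar{\mathcal{O}}(\varphi)
\]
are nef, and this remains true if $\varphi$ is replaced by $-\varphi$. All the heights considered below are bounded from below. By (ii), the lower bound \eqref{yuan} therefore applies to the lower limit of their means over $S_n$.

We first take $\bar A=\bar L+\bar H_0+\bar H_1$ and $\bar B=0$. By (i) and (iii), $\bar A^{D+1}$ is bounded independently of $m$. Products of nef bundles are nonnegative, so all products of $D+1$ factors taken among $\bar L$, $\bar H_0$, $\bar H_1$ are bounded independently of $m$.

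We now take $\bar A=\bar L+s\bar H_1$ and $\bar B=s\bar H_0$, where $s\in(0,1]$ is rational. Expanding \eqref{yuan} and using $\bar L^{D+1}\geq0$ and $L_m^D\geq c$, we get
\[
\varepsilon_m+s\liminf_n\nu_n(\varphi)\;\geq\; s\,\mu_m'(\varphi)-Cs^2 ,
\]
with $C$ independent of $m$ and $s$. The same holds for $-\varphi$. Choosing $s$ comparable to $\sqrt{\varepsilon_m}$, we obtain
\[
\limsup_n\big|\nu_n(\varphi)-\mu_m'(\varphi)\big|\leq C\sqrt{\varepsilon_m}.
\]
Since $\varepsilon_m\to0$, both sequences converge, and they have the same limit.
\end{proof}

\end{document}
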